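# Logarithmically many summands create convexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu$ be any log-concave probability measure on $\mathbb R^n$ and let $A$ be any Borel set. We prove that the Minkowski average of $O_\delta(\log n)$ copies of $A$ contains a convex set that covers $A$ up to measure $\delta$. The order $\log n$ is optimal, even for Gaussian measure and arbitrary convex combinations. In that case the previous bounds were $\Omega(\sqrt{\log\log n})$ and $n+1$. We deduce that the number of summands in Talagrand's convexity problem, over all centered log-concave measures, is $\Theta(\log n)$.

## 1. Introduction

Throughout, $n\ge2$, and a *log-concave measure* is a probability measure on $\mathbb R^n$ with a log-concave density. The standard Gaussian measure is $\gamma_n$. For $A\subset\mathbb R^n$ put
$$A^{(m)}=A+\dots+A\quad(m\text{ terms}),\qquad A(m)=\tfrac1m A^{(m)}.$$
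Let $\operatorname{conv}_m(A)\supset A(m)$ be the set of convex combinations of $m$ points of $A$.

Carathéodory's theorem says that $\operatorname{conv}_{n+1}(A)$ is convex. Talagrand [T1, T2] asked how many operations are needed if $A$ is large and one wants only a large convex part of its hull.

### Previous results

* **Gaussian sums.** Building on Song [S], Hua, Song and Tudose [HST] proved that there is a universal $q$ such that $A^{(q)}$ contains a convex body of Gaussian measure at least $1/2$ whenever $\gamma_n(A)>2/3$. Mazhar [M] showed that $q=3$ works, and gave a finite construction of such a body in a dilated triple sum when $\gamma_n(A)>5/6$. See also Ercan [Er, §14]. These results rest on a representation theorem specific to Gaussian vectors.
* **Convex combinations.** Johnston [J] found sets of Gaussian measure $1-o(1)$ for which $\operatorname{conv}_m(A)$ contains no large convex set when $m\le c\sqrt{\log\log n}$. I know of no upper bound of smaller order than Carathéodory's, even for $\gamma_n$.
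* **Other measures.** Song [S, Problem 0.8] asked what survives beyond the Gaussian case, in particular for log-concave measures. The Shapley–Folkman–Starr theory (see [FMMZ]) applies to arbitrary sets. It shows that $A(m)$ is close to a convex set, but not that it contains one.

### New results

**Theorem 1.** There is a universal constant $C$ with the following property. Let $\mu$ be log-concave on $\mathbb R^n$, let $A$ be Borel, and let $0<\delta\le1/2$. For every integer $m\ge\delta^{-C}\log n$ there is a compact convex set $K$ such that
$$K\subset\frac{A+\dots+A}{m}\qquad\text{and}\qquad\mu(A\setminus K)\le\delta .$$

No symmetry, dilation or density threshold is involved. For example, if $A$ fills 1% of a convex body, then the average of $O(\log n)$ copies of $A$ contains a convex body covering 99% of $A$.

The main step is the following theorem. Write $b(\nu)$ for the barycenter of $\nu$, and $\rho^A=\rho(\,\cdot\mid A)$.

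**Theorem 2.** Let $\rho$ be log-concave with compact support, let $0<\alpha\le1/2$, and let $A$ be compact with $\rho(A)\ge\alpha$. Then $b(\rho^A)\in A(m)$ for every integer $m\ge\alpha^{-C}\log n$, where $C$ is universal.

Theorem 1 also bounds the number of summands in Talagrand's problem, in the formulation of [HST], for every centered log-concave measure.

**Corollary 3.** Let $\mu$ be log-concave with $b(\mu)=0$, and let $\mu(A)\ge2/3$. For $m\ge C\log n$, the sum $A^{(m)}$ contains a convex body of measure at least $1/2$.

The order $\log n$ is optimal in both Theorem 1 and Corollary 3.

**Theorem 4.** The following hold for all sufficiently large $n$.

(a) There is a compact set $A=[-1,1]A$ with $\gamma_n(A)=1-o(1)$ such that, for $m\le\frac1{48}\log n$, every convex subset of $\operatorname{conv}_m(A)$ has Gaussian measure less than $\exp(-n^{1/3})$.

(b) There are a centered log-concave $\mu$ and a closed set $A$ with $\mu(A)=1-o(1)$ such that, for $m\le\frac14\log n$ and every $\Lambda\ge1$, every convex subset of $\Lambda A^{(m)}$ has measure at most $n^{-0.6}$.

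In particular, the largest value of Johnston's *effective Carathéodory number*, over sets of Gaussian measure at least $1/2$, is $\Theta(\log n)$.

### Method

We run $m$ copies of Eldan's stochastic localization [El] of $\rho^A$. Their barycenters are martingales that approach $A$. We correlate the driving noises so that the sum of the barycenters stays fixed.

This is possible, with bounded correlation, as long as no copy dominates the others in any direction (Lemma 6). A matrix Chernoff bound for correlated Brownian motions (Lemma 7) shows that $O(\log n)$ copies maintain this condition for all time. An initial phase makes the measures strongly log-concave. It produces a small error, which an exponential tilt removes.

Cancelling Brownian noises is in the spirit of [S, Lemma 2.4]. The passage from barycenters to convex sets adapts the softmax potential of [HST].

## 2. Log-concave measures

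The letters $c,C$ denote positive universal constants. Inequalities between symmetric matrices are in the positive semidefinite order, and $\|\cdot\|$ is the operator norm.

We use the recently proved Kannan–Lovász–Simonovits conjecture ([BKL, Theorem 1.1]; see also [BK]). It gives a universal $C_0\ge1$ such that, for every log-concave $\rho$ and every locally Lipschitz $f\in L^2(\rho)$,
$$\operatorname{Var}_\rho f\le C_0\|\operatorname{Cov}\rho\|\int|\nabla f|^2\,d\rho.\tag{P}$$
All our bounds depend polynomially on $C_0$. Klartag's earlier estimate $C_0\le C\log n$ [K] therefore already gives Theorems 1 and 2 with a power of $\log n$ in place of $\log n$.

Let $Y\sim\rho$, $\bar Y=Y-b(\rho)$, $\Sigma=\operatorname{Cov}\rho$ and $p=\rho(A)>0$. Apply (P) to quadratic forms and use Cauchy–Schwarz. For every $g\in L^2(\rho)$ this gives
$$\big\|\mathbb E[g(Y)(\bar Y\bar Y^T-\Sigma)]\big\|_{HS}^2\le4C_0\|\Sigma\|^2\,\mathbb Eg(Y)^2.\tag1$$

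Call $\rho$ *$q$-strongly log-concave* if its density times $e^{q|y|^2/2}$ is log-concave. The Brascamp–Lieb inequality, applied to $\rho$ and its exponential tilts, then gives
$$\Sigma\le I/q,\qquad \mathbb Ee^{\langle v,\bar Y\rangle}\le e^{|v|^2/(2q)}.\tag2$$
Hence $\mathbb E\exp(q\langle v,\bar Y\rangle^2/4)\le\sqrt2$ for unit vectors $v$. Jensen's inequality under $\rho^A$ now gives
$$|b(\rho^A)-b(\rho)|^2\le\frac2q\log\frac1p,\qquad\|\operatorname{Cov}\rho^A\|\le\frac4q\log\frac2p.\tag3$$

A log-concave density on $\mathbb R$ with variance $V$ is bounded by $V^{-1/2}$ [LV, Lemma 5.5]. Any density bounded by $M$ has variance at least $1/(12M^2)$. Applying these facts to one-dimensional marginals, we obtain for every log-concave $\rho$
$$\operatorname{Cov}\rho^A\ge\frac{p^2}{12}\operatorname{Cov}\rho.\tag4$$

**Lemma 5.** Let $Y$ be log-concave, let $G$ be an independent standard Gaussian vector, and let $s>0$. Put $\Theta=sY+\sqrt s\,G$ and $\Sigma^*=\operatorname{Cov}(Y\mid\Theta)$.

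(a) For every random variable $0\le w\le1$ on the same probability space,
$$\mathbb E[w\Sigma^*]\ge c(\mathbb Ew)^3\,\mathbb E\Sigma^*.$$

(b) If $\operatorname{Cov}Y=I$ and $s=1$, then $\mathbb E\Sigma^*\ge I/(1+2C_0)$.

*Proof.* Fix a unit vector $v$. Put $\xi=\langle v,Y\rangle$ and $V=\operatorname{Var}(\xi\mid\Theta)$.

(a) Let $f$ be the log-concave density of $(\xi,\Theta)$. Adjoin a variable $Z$ so that $(\xi,\Theta,Z)$ has the log-concave density $e^{-z}\mathbf 1\{f(x,\theta)\ge e^{-z}\}$. Given $(\Theta,Z)$, the variable $\xi$ is uniform on an interval. Its length $\ell$ is a concave function of $(\Theta,Z)$ on their support.

The law of total variance gives $\mathbb E[\ell^2\mid\Theta]\le12V$. Direct integration shows that $\mathbb E[1/\ell\mid\Theta]$ is the supremum of the conditional density of $\xi$, so it is at most $V^{-1/2}$. By Jensen's inequality,
$$V\le\mathbb E[\ell^2\mid\Theta]\le12V.$$

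By Prékopa's theorem, $h(r)=\mathbb P(\ell>r)$ is log-concave, and $h(0)=1$. Put $r=\frac12\sqrt{\mathbb EV}$. If $h(r)\le1/e$, then $h(ur)\le e^{-u}$ for $u\ge1$. This would give $\mathbb E\ell^2\le(1+4/e)r^2<\mathbb EV$, which is impossible. Hence $h(r)>1/e$, and log-concavity gives
$$\mathbb P(\ell\le ur)\le u\qquad(u>0).$$

On the event $\{V\le u^2\mathbb EV\}$, Markov's inequality gives $\mathbb P(\ell\le10ur\mid\Theta)\ge1/2$. Thus $\mathbb P(V\le u^2\mathbb EV)\le20u$. Taking $u=\mathbb Ew/40$ yields $\mathbb E[wV]\ge\frac12u^2\,\mathbb Ew\,\mathbb EV$.

(b) The conditional law of $Y$ is $1$-strongly log-concave, so $\Sigma^*\le I$. The function $\theta\mapsto\mathbb E[\xi\mid\Theta=\theta]$ has gradient $\Sigma^*v$ and variance $1-\mathbb EV$. Applying (P) to $\Theta$ gives
$$1-\mathbb EV\le2C_0\,\mathbb E|\Sigma^*v|^2\le2C_0\,\mathbb EV.\qquad∎$$

## 3. Coupled localizations

### One process

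We recall standard facts on stochastic localization; see [El, KL]. Let $\rho$ be log-concave with compact support, and let $p_0=\rho(A)>0$. Define the probability measures
$$\rho_{\theta,Q}(dy)\propto e^{\langle\theta,y\rangle-\langle Qy,y\rangle/2}\rho(dy).$$

Let $D=D(t,\theta,Q)$ be a symmetric matrix with $0<D\le I$, measurable in $t$ and uniformly Lipschitz in $(\theta,Q)$. Given $Y\sim\rho$ and an independent Brownian motion $B$, solve
$$d\theta_t=D_t^2Y\,dt+D_t\,dB_t,\qquad dQ_t=D_t^2\,dt,\qquad\theta_0=0,\quad Q_0=0.$$
Call the resulting law $\mathbb P$, and put $\hat{\mathbb P}=\mathbb P(\,\cdot\mid Y\in A)$. Note that $\hat{\mathbb P}\le\mathbb P/p_0$.

Let $\mathcal F_t$ be the filtration of $\theta$. The law of $Y$ given $\mathcal F_t$ is $\rho_t=\rho_{\theta_t,Q_t}$ under $\mathbb P$, and it is $\rho_t^A$ under $\hat{\mathbb P}$. We write

* $a_t,\Sigma_t$ for the barycenter and covariance of $\rho_t$;
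* $\hat a_t,\hat\Sigma_t$ for those of $\rho_t^A$;
* $p_t=\rho_t(A)$.

Under $\hat{\mathbb P}$ there is a Brownian motion $W$ such that
$$d\theta_t=D_t^2\hat a_t\,dt+D_t\,dW_t,\qquad dQ_t=D_t^2\,dt,\qquad d\hat a_t=\hat\Sigma_tD_t\,dW_t.\tag5$$
The support of $\rho$ is compact, so these coefficients are bounded and Lipschitz in $(\theta,Q)$. Hence $(\theta,Q)$ is a function of $W$.

On $\mathcal F_t$ we have $d\hat{\mathbb P}/d\mathbb P=p_t/p_0$. Together with optional stopping, this gives
$$\hat{\mathbb E}[1/p_t]=1/p_0,\qquad\hat{\mathbb P}\big(\inf_tp_t<\varepsilon p_0\big)\le\varepsilon.\tag6$$

Finally, when $D\equiv I$ we have $\theta_t=tY+B_t$. Under $\mathbb P$ there is then a Brownian motion $W'$ with
$$d\Sigma_t=\sum_iH_i\,dW'_i-\Sigma_t^2\,dt,\qquad H_i=\int(y-a_t)_i\,(y-a_t)(y-a_t)^T\,d\rho_t.\tag7$$

### Several processes

Call $W=(W_1,\dots,W_m)$ *admissible* if each $W_j$ is a standard Brownian motion in $\mathbb R^n$ for a common filtration, and $d\langle W\rangle_t=\Gamma_t\,dt$ with $\Gamma_t\le2I_{mn}$.

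**Lemma 6 (cancellation).** Consider $m$ equations of the form (5), possibly for different measures. Let $\sigma_j=\sigma_j(t,\theta_j,Q_j)$ be $n\times n$ matrices, measurable in $t$ and continuous in $(\theta_j,Q_j)$. Put $\sigma=(\sigma_1\ \cdots\ \sigma_m)$, and fix $r>0$.

The equations can be solved with an admissible driving noise such that $\sigma\Gamma_t=0$ whenever
$$\max_j\|\sigma_j\|^2\le r\qquad\text{and}\qquad\sum_j\sigma_j\sigma_j^T\ge6rI.\tag8$$

*Proof.* Assume (8). The orthogonal projection $P=\sigma^T(\sigma\sigma^T)^{-1}\sigma$ has diagonal blocks with $\|P_{jj}\|\le1/6$.

For a symmetric block diagonal matrix $E$, let $T(E)$ be the block diagonal part of $(I-P)E(I-P)$. Then
$$T(E)_{jj}-E_{jj}=-P_{jj}E_{jj}-E_{jj}P_{jj}+(PEP)_{jj}.$$
Since $-\|E\|P\le PEP\le\|E\|P$, we get $\|T(E)-E\|\le\|E\|/2$. By the Neumann series, $E=T^{-1}(I)$ exists and satisfies $\|E-I\|\le1$. Therefore $\Gamma=(I-P)E(I-P)$ satisfies $\sigma\Gamma=0$ and belongs to the compact convex set
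$$\mathcal C=\{\Gamma:\ 0\le\Gamma\le2I,\ \ \Gamma_{jj}=I\text{ for all }j\}.$$

The map $\sigma\mapsto\Gamma$ is continuous on the closed set defined by (8). Extend it to a continuous $\mathcal C$-valued map on all $\sigma$, using Tietze's theorem and the nearest-point projection onto $\mathcal C$.

Add the equation $dW=\Gamma(\sigma)^{1/2}d\widetilde B$ to the system, where $\widetilde B$ is a Brownian motion in $\mathbb R^{mn}$. The coefficients are bounded and continuous in space, so a weak solution exists [SV, Theorem 6.1.7]. Each $W_j$ is a Brownian motion by Lévy's characterization. ∎

In this coupling, each individual path $(\theta_j,Q_j)$ keeps its law under $\hat{\mathbb P}$.

We will use three standard properties of the function $\operatorname{tr}e^S$ on symmetric matrices. It is increasing, it is convex, and its second derivative in a direction $H$ is at most $\operatorname{tr}(e^SH^2)$.

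**Lemma 7 (concentration).** Let $W$ be admissible. Let $0\le F_j\le I$ be a random symmetric $n\times n$ matrix that is a measurable function of the whole path $W_j$. If $\sum_j\mathbb EF_j\ge4uI$, then $\sum_jF_j\ge uI$ with probability at least $1-ne^{-u/2}$.

*Proof.* Let $M_j(t)=\mathbb E[F_j\mid W_j(s),\,s\le t]$. By martingale representation, $dM_j=\sum_iH_{ji}\,dW_{ji}$ with symmetric matrices $H_{ji}$.

Put $N_j=(2I-M_j)^{-1}\le I$ and $L_{ji}=N_jH_{ji}N_j$. Itô's formula gives
$$dN_j=\sum_iL_{ji}\,dW_{ji}+\sum_iL_{ji}N_j^{-1}L_{ji}\,dt.$$
The drift is at least $\sum_iL_{ji}^2$.

Put $N=\sum_jN_j$ and consider $\operatorname{tr}e^{-N}$. The first-order part of its drift is at most $-\sum_{j,i}\operatorname{tr}(e^{-N}L_{ji}^2)$. Its Hessian is positive semidefinite and $\Gamma\le2I$, so the second-order part is at most $\sum_{j,i}\operatorname{tr}(e^{-N}L_{ji}^2)$. Hence $\operatorname{tr}e^{-N}$ is a bounded supermartingale.

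For $0\le x\le1$,
$$\frac12+\frac x4\le\frac1{2-x}\le\frac12+\frac x2.$$
Comparing the times $0$ and $\infty$ gives
$$\mathbb E\operatorname{tr}\exp\Big(-\frac12\sum_jF_j\Big)\le\operatorname{tr}\exp\Big(-\frac14\sum_j\mathbb EF_j\Big)\le ne^{-u}.$$
Markov's inequality completes the proof. ∎

## 4. Exact sums for strongly log-concave measures

**Proposition 8.** Let $0<\alpha,\beta\le1/2$ and $m\ge(\alpha\beta)^{-C}\log n$. Let $\rho_1,\dots,\rho_m$ be compactly supported and $1$-strongly log-concave, and let $A$ be compact. Put $J=\{j:\rho_j(A)\ge\alpha\}$, and suppose that
$$\min_j\rho_j(A)\ge m^{-5},\qquad\sum_{j\in J}\operatorname{Cov}\rho_j\ge\beta mI.$$
Then $\sum_jb(\rho_j^A)\in A^{(m)}$.

*Proof.* Localize each $\rho_j$ with $D\equiv I$, and denote the two laws by $\mathbb P_j$ and $\hat{\mathbb P}_j$. Put
$$X_j(t)=(1+t)\Sigma_j(t),\qquad\hat X_j(t)=(1+t)\hat\Sigma_j(t).$$
We will couple the processes so that $\sigma_j=\hat X_j$ satisfies (8) at all times, with positive probability.

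*Step 1: a finite time grid.* By (2), $0\le X_j\le I$. By (7), the drift of $X_j$ under $\mathbb P_j$ is $(X_j-X_j^2)/(1+t)\ge0$. Thus $X_j$ is a bounded matrix submartingale, and it has a limit at $t=\infty$. For $s<t$, the submartingale property gives
$$\mathbb E_j\|X_j(t)-X_j(s)\|_{HS}^2\le\mathbb E_j\operatorname{tr}X_j(t)^2-\mathbb E_j\operatorname{tr}X_j(s)^2.$$
So both $\mathbb E_j\operatorname{tr}X_j$ and $\mathbb E_j\operatorname{tr}X_j^2$ are continuous nondecreasing functions from $[0,\infty]$ to $[0,n]$.

Let $\eta>0$, to be chosen below. There is a deterministic grid $0=t_0<\dots<t_N=\infty$, with $N\le2mn/\eta^3+1$, such that each of these $2m$ functions increases by at most $\eta^3$ on each interval. Define
$$E_{jk}=\Big\{\sup_{t_k\le t\le t_{k+1}}\|X_j(t)-X_j(t_k)\|\le2\eta\Big\}.$$

We claim that $\mathbb P_j(E_{jk}^c)\le2\eta$. On $[t_k,t_{k+1}]$ put $M(t)=\mathbb E_j[X_j(t_{k+1})\mid\mathcal F_t]$. The matrix $M(t)-X_j(t)$ is positive semidefinite, and its trace is a supermartingale with initial mean at most $\eta^3$. The process $M(t)-X_j(t_k)$ is a martingale whose mean squared Hilbert–Schmidt norm is at most $\eta^3$. By the maximal inequalities, each of the two exceeds $\eta$ in norm with probability at most $\eta$. This proves the claim.

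*Step 2: a lower bound in mean.* For $j\in J$, let $G_j=\{\inf_tp_j(t)\ge\alpha/2\}$. By (6), $\hat{\mathbb P}_j(G_j)\ge1/2$. Apply Lemma 5(a) with $w=\mathbf 1_A(Y)\mathbf 1_{G_j}$, whose mean is at least $\rho_j(A)/2$. For a universal $0<c_1\le1$ we obtain
$$\hat{\mathbb E}_j[X_j(t)\mathbf 1_{G_j}]\ge c_1\alpha^2\,\mathbb E_jX_j(t)\ge c_1\alpha^2\operatorname{Cov}\rho_j.$$
At $t=0$ this holds because $X_j(0)$ is deterministic.

Set $\kappa=c_1\alpha^2\beta/8$ and $\eta=\alpha\kappa/4$. For $k<N$ define
$$F_{jk}=X_j(t_k)\mathbf 1_{G_j\cap E_{jk}}\quad(j\in J),\qquad F_{jk}=0\quad(j\notin J).$$
For $j\in J$ we have $\hat{\mathbb P}_j(E_{jk}^c)\le2\eta/\alpha=\kappa/2$. Hence $\sum_j\hat{\mathbb E}_jF_{jk}\ge4\kappa mI$.

*Step 3: the coupling.* Apply Lemma 6 with $\sigma_j=\hat X_j$ and $r=(32\log m)^2$. By Lemma 7 and (6), outside an event of probability at most $Nne^{-\kappa m/2}+1/m$ we have
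$$\sum_jF_{jk}\ge\kappa mI\ \text{ for all }k<N,\qquad\inf_tp_j(t)\ge m^{-7}\ \text{ for all }j.\tag9$$
If $C$ is large enough, (9) has positive probability.

Assume (9), and let $t\ge0$. By (3), $\|\hat X_j(t)\|\le4\log(2m^7)\le\sqrt r$. By (4) and the definition of $E_{jk}$,
$$\sum_j\hat X_j(t)\ge\frac{\alpha^2}{48}\sum_{j\in J}X_j(t)\mathbf 1_{G_j}\ge\frac{\alpha^2}{48}(\kappa-2\eta)mI\ge\frac{\alpha^2\kappa}{96}mI.$$
By Cauchy–Schwarz and the assumption on $m$,
$$\sum_j\hat X_j(t)^2\ge\frac1m\Big(\sum_j\hat X_j(t)\Big)^2\ge\Big(\frac{\alpha^2\kappa}{96}\Big)^2mI\ge6rI.$$
Thus (8) holds at every time.

By (5), the martingale $\sum_j\hat a_j(t)$ has zero quadratic variation on the event (9). Almost surely on that event, it therefore equals $\sum_jb(\rho_j^A)$ for all $t$. On the same event,
$$\operatorname{dist}(\hat a_j(t),A)^2\le\operatorname{tr}\hat\Sigma_j(t)\le\frac{n\sqrt r}{1+t}\longrightarrow0.$$
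Since $A^{(m)}$ is compact, it contains $\sum_jb(\rho_j^A)$. ∎

**Corollary 9.** In Proposition 8, enlarge $C$ and assume $\min_j\rho_j(A)\ge m^{-2}$. Then $A^{(m)}$ contains the Euclidean ball of radius $c\alpha^4\beta m$ centered at $\sum_jb(\rho_j^A)$.

*Proof.* For $|\lambda|\le1$, let $\rho_{j,\lambda}\propto e^{\langle\lambda,y\rangle}\rho_j$. By (2), $\int(d\rho_j/d\rho_{j,\lambda})\,d\rho_j\le e$. Cauchy–Schwarz then gives
$$\rho_{j,\lambda}(E)\ge\rho_j(E)^2/e\quad\text{for every Borel set }E.$$

Let $V$ be the variance of $\langle v,y\rangle$ under $\rho_j$. For any real $s$, the set $\{|\langle v,y\rangle-s|\ge\sqrt V/4\}$ has $\rho_j$-measure at least $1/2$. It follows that
$$\operatorname{Cov}\rho_{j,\lambda}\ge\frac{\operatorname{Cov}\rho_j}{64e}.$$
The tilted measures therefore satisfy the hypotheses of Proposition 8 with parameters $\alpha^2/e$ and $\beta/(64e)$.

Put $\varphi(\lambda)=\sum_j\log\int_Ae^{\langle\lambda,y\rangle}d\rho_j$. On the unit ball, Proposition 8 and (4) give
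$$\nabla\varphi(\lambda)=\sum_jb(\rho_{j,\lambda}^A)\in A^{(m)},\qquad\nabla^2\varphi(\lambda)\ge c_2\alpha^4\beta mI.$$
Suppose $|z-\nabla\varphi(0)|<c_2\alpha^4\beta m/2$. Then $\varphi(\lambda)-\langle z,\lambda\rangle$ is larger at every point of the unit sphere than at $0$. It has an interior minimum, and there $\nabla\varphi(\lambda)=z$. ∎

## 5. Proof of Theorem 2

The statement is affinely invariant, so assume $\operatorname{Cov}\rho=I$. Put
$$R=256\,C_0\log(mn/\alpha),\qquad t_0=2/R,\qquad q_t=\max\{t_0,\lambda_{\min}(Q_t)\}.$$
Localize $\rho$ on the time interval $[0,1]$ with the control
$$D_t=I\quad(t\le t_0),\qquad D_t=\Big(I+\frac{\Sigma_t}{Rq_t}\Big)^{-1/2}\quad(t>t_0).$$
This control slows the process in directions of large variance. Put $\sigma_t=\Sigma_tD_t$, a positive semidefinite matrix. We first prove four estimates for a single process.

*Step 1: $\rho_1$ is $\frac12$-strongly log-concave.* For $t\ge t_0$ we have $q_t=\lambda_{\min}(Q_t)$, so $\Sigma_t\le I/q_t$ by (2). For almost every $t>t_0$ this gives
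$$q_t'\ge\lambda_{\min}(D_t^2)\ge\Big(1+\frac1{Rq_t^2}\Big)^{-1},\qquad\text{that is,}\qquad\Big(q_t-\frac1{Rq_t}\Big)'\ge1.$$
Integrating, $q_1\ge(t_0-\frac12)+(1-t_0)=\frac12$.

*Step 2: an upper bound.* For $t>t_0$ we have $D_t\Sigma_tD_t\le Rq_tI$, so
$$\|\sigma_t\|^2\le\|\Sigma_t\|\,\|D_t\Sigma_tD_t\|\le R.\tag{10}$$
The same bound holds before the time $\tau=\inf\{t:\|\Sigma_t\|\ge2\}$.

We estimate $\tau$ by the usual argument [El, KL]. Before $\tau\wedge t_0$, inequality (1) with $g=\langle v,\bar Y\rangle$ shows that the matrices in (7) satisfy
$$\sum_i|H_iv|^2\le32C_0|v|^2.$$
For $\lambda>0$, the drift of $\operatorname{tr}e^{\lambda\Sigma_t}$ is therefore at most $16C_0\lambda^2\operatorname{tr}e^{\lambda\Sigma_t}$. Hence
$$e^{2\lambda}\,\mathbb P(\tau\le t_0)\le ne^{\lambda+16C_0\lambda^2t_0}.$$
Taking $\lambda=1/(32C_0t_0)$ gives
$$\hat{\mathbb P}(\tau\le t_0)\le\frac n\alpha e^{-R/(128C_0)}\le\frac1{10m}.\tag{11}$$

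*Step 3: a lower bound.* Put $Z_t=\Sigma_t(I+\Sigma_t)^{-1}$ and $F_t=Z_t\mathbf 1\{p_t\ge\alpha/2\}$. Then $0\le F_t\le I$ and $F_t\le\Sigma_t$. Since $Rq_t\ge2$, also $F_t\le\sigma_t$. We claim that
$$\hat{\mathbb E}F_t\ge4\beta I\quad(0\le t\le1),\qquad\text{where }\beta=c\alpha^2.\tag{12}$$

Fix $t$, and note that $Q_t\le I$. Under $\mathbb P$, take an independent standard Gaussian vector $G'$ and set
$$\Theta=\theta_t+(I-Q_t)Y+(I-Q_t)^{1/2}G'.$$
Then
$$\Theta-Y=\int_0^tD_s\,dB_s+(I-Q_t)^{1/2}G'.$$
Given $Y$, this is the terminal value of a continuous martingale with total quadratic variation $I$. It is therefore a standard Gaussian vector independent of $Y$.

By Bayes' formula, the law of $Y$ given $(\mathcal F_t,\Theta)$ is $\rho_{\Theta,I}$. Its covariance is the matrix $\Sigma^*$ of Lemma 5 with $s=1$. Put $S=\mathbb E[\Sigma^*\mid\mathcal F_t]$. Then $S\le I$ by (2), and $S\le\Sigma_t$ by the law of total variance. Hence
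$$\langle Z_tv,v\rangle=\min_{v_1+v_2=v}\big(\langle\Sigma_tv_1,v_1\rangle+|v_2|^2\big)\ge\tfrac12\langle Sv,v\rangle.$$

The variable $w=p_t\mathbf 1\{p_t\ge\alpha/2\}$ is $\mathcal F_t$-measurable, and $\mathbb Ew\ge p_0/2$. Both parts of Lemma 5 now give
$$\hat{\mathbb E}F_t=\frac{\mathbb E[wZ_t]}{p_0}\ge\frac{\mathbb E[w\Sigma^*]}{2p_0}\ge cp_0^2I.$$
This proves (12).

*Step 4: the effect of conditioning.* Condition on $\mathcal F_t$, and let $U=\Sigma_t^{-1/2}(Y-a_t)$. This vector is centered and log-concave, with covariance $I$. Put
$$\Delta=\mathbb E[UU^T-I\mid Y\in A],\qquad h=\mathbb E[U\mid Y\in A].$$
Inequality (1), with $g=\mathbf 1_A/p_t$, gives $\|\Delta\|_{HS}^2\le4C_0/p_t$. Jensen's inequality gives $|h|^2\le1+\|\Delta\|$. Moreover
$$\hat\Sigma_t-\Sigma_t=\Sigma_t^{1/2}(\Delta-hh^T)\Sigma_t^{1/2}.$$
Consequently, whenever (10) holds,
$$\|(\hat\Sigma_t-\Sigma_t)D_t\|_{HS}^2\le CR/p_t.\tag{13}$$

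*Step 5: the coupling.* Couple $m$ copies of (5) by Lemma 6, with $\sigma_j=\Sigma_jD_j$ and $r=R$. If the exponent in the hypothesis $m\ge\alpha^{-C}\log n$ is large enough, then
$$\beta^2m\ge6R,\qquad2mn^2Re^{-\beta m/2}\le1.$$

Let $\chi_t$ be the indicator that (10) holds for every copy at time $t$. For each fixed $t$, Lemma 7 and (12) give $\sum_jF_j(t)\ge\beta mI$ with probability at least $1-ne^{-\beta m/2}$. In that case
$$\sum_j\sigma_j^2\ge\frac1m\Big(\sum_j\sigma_j\Big)^2\ge\beta^2mI\ge6RI.$$
If also $\chi_t=1$, then (8) holds and $\sigma\Gamma_t=0$. It follows that
$$\mathbb E\Big|\int_0^1\chi_t\sum_j\sigma_j\,dW_j\Big|^2\le2mnR\cdot ne^{-\beta m/2}\le1.$$
By $\Gamma\le2I$, (13) and (6),
$$\mathbb E\Big|\int_0^1\chi_t\sum_j(\hat\Sigma_j-\Sigma_j)D_j\,dW_j\Big|^2\le CmR/\alpha.$$

By (11), $\chi\equiv1$ with probability at least $0.9$. On that event, (5) shows that the two integrals add up to $\sum_j\hat a_j(1)-m\,b(\rho^A)$. Hence, with probability at least $0.8$,
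$$\Big|\sum_j\hat a_j(1)-m\,b(\rho^A)\Big|\le C\sqrt{mR/\alpha}.\tag{14}$$
By (6) and Lemma 7, each of the following has probability at least $0.9$:
$$\min_jp_j(1)\ge\frac\alpha{10m}\ge m^{-2},\qquad\sum_{j:\,p_j(1)\ge\alpha/2}\Sigma_j(1)\ge\beta mI.\tag{15}$$

Fix an outcome satisfying (14) and (15). By Step 1, the $m$ measures at time $1$ become $1$-strongly log-concave under the map $y\mapsto y/\sqrt2$. Apply Corollary 9 with parameters $\alpha/2$ and $\beta/2$, and scale back. We find that $A^{(m)}$ contains the ball of radius $c\alpha^6m$ centered at $\sum_j\hat a_j(1)$.

For $m\ge\alpha^{-C}\log n$ with $C$ large, this radius exceeds the right side of (14). Therefore $m\,b(\rho^A)\in A^{(m)}$. ∎

## 6. From barycenters to convex sets

*Proof of Theorem 1.* Replace $A$ by a compact subset, losing measure at most $\delta/2$. Condition $\mu$ on a large ball containing this subset, which can only increase the measure of subsets of $A$. We may thus assume that $A$ and the support of $\mu$ are compact.

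Put $\alpha=\delta/4$. It suffices to find a compact convex $K\subset A(m)$ with $\mu(A\setminus K)\le2\alpha$. If $\mu(A)\le2\alpha$, take $K=\varnothing$. So assume $\mu(A)>2\alpha$.

Let $H$ be the convex hull of the support of $\mu^A$. If the open set $\operatorname{int}H\setminus A(m)$ is empty, take $K=H$. Otherwise choose a dense sequence $x_1,x_2,\dots$ in it.

Fix $N$. For $v_1,\dots,v_N\in\mathbb R^n$ put $\ell_i(y)=1+\langle v_i,y-x_i\rangle$, and minimize
$$\mathcal J(v_1,\dots,v_N)=\int_A\log\Big(1+\sum_{i\le N}e^{\ell_i(y)}\Big)\,d\mu(y).$$
We have $\mathcal J\ge\max_i\int_A\langle v_i,y-x_i\rangle_+\,d\mu$. Each $x_i$ is interior to $H$, so this lower bound tends to infinity with $\max_i|v_i|$. Hence a minimizer exists.

At the minimizer, the functions
$$f_i=\frac{e^{\ell_i}}{1+\sum_ke^{\ell_k}}$$
are log-concave and satisfy $\int_A(y-x_i)f_i(y)\,d\mu(y)=0$. Thus the log-concave measure $\rho_i\propto f_i\mu$ has $b(\rho_i^A)=x_i\notin A(m)$. Theorem 2 forces $\rho_i(A)<\alpha$. Summing over $i$ gives
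$$\int_A\sum_if_i\,d\mu\le\alpha\int\sum_if_i\,d\mu\le\alpha.$$

The compact convex set
$$K_N=\Big\{y\in H:\sum_{i\le N}e^{\ell_i(y)}\le1\Big\}$$
contains none of $x_1,\dots,x_N$. On $H\setminus K_N$ we have $\sum_if_i\ge1/2$. Hence $\mu(A\setminus K_N)\le2\alpha$.

By Blaschke's selection theorem, a subsequence of the $K_N$ converges to a compact convex set $K\subset H$. Every neighborhood of $K$ eventually contains the terms of this subsequence. So $\mu(A\cap K)\ge\mu(A)-2\alpha>0$, and $K$ has nonempty interior.

By convexity, each interior point of $K$ eventually lies in the terms of the subsequence. Hence $\operatorname{int}K$ contains no $x_i$, and by density $\operatorname{int}K\subset A(m)$. Since $A(m)$ is closed, $K\subset A(m)$. ∎

*Proof of Corollary 3.* Apply Theorem 1 with $\delta=1/60$. Then $\mu(K)\ge0.65>1-1/e$. By Grünbaum's inequality [LV, Lemma 5.12], every closed half-space containing $b(\mu)=0$ has measure at least $1/e$. Hence $0\in K$, and $K\subset mK\subset A^{(m)}$. ∎

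## 7. Proof of Theorem 4

**(a)** Let $g$ be a standard normal variable and let $G\sim\gamma_n$. Put
$$t=\sqrt{\tfrac1{12}\log n},\qquad p=\mathbb P(|g|>t),\qquad\tau=\mathbb E[g\mid g>t]\in(t,\,t+1/t].$$
Let $\psi(y)=\sum_i(|y_i|-t)_+$ and
$$\Psi=\mathbb E\psi(G)=np(\tau-t)=n^{23/24-o(1)}.$$
Define
$$A_0=\big\{y:\ |y|\le n,\ \ \psi(y)\le\Psi+n^{0.7},\ \ \#\{i:|y_i|\ge2t\}\ge n^{0.8}\big\},\qquad A=[-1,1]A_0.$$
We have $\operatorname{Var}\psi(G)\le n$ and $n\,\mathbb P(|g|\ge2t)=n^{5/6-o(1)}$. Chebyshev's inequality gives $\gamma_n(A)=1-o(1)$.

Let $K$ be convex with $\gamma_n(K)\ge\varepsilon:=\exp(-n^{1/3})$. We find a point of $K$ outside $\operatorname{conv}_m(A)$.

Partition $\mathbb R^n$ into boxes according to the pattern $s_i=\operatorname{sign}(y_i)\mathbf 1\{|y_i|>t\}$. By Hoeffding's inequality, the patterns with fewer than $np-n^{0.7}$ nonzero entries have total probability at most $\varepsilon/2$. So there is a pattern $s$ with at least $np-n^{0.7}$ nonzero entries whose box gives $K$ conditional probability at least $\varepsilon/2$.

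Gaussian measure conditioned on this box is $1$-strongly log-concave, with barycenter $\tau s$. Condition it further on $K$, and let $x\in K$ be the new barycenter. By (3), $|x-\tau s|\le n^{0.2}$. Hence
$$\sum_i|x_i-\tau s_i|\le n^{0.7}.$$

Suppose that $x\in\operatorname{conv}_m(A)$ with $m\le\frac1{48}\log n=t^2/4$. Since $A_0=-A_0$, we can write $x=\sum_{j\le m}\lambda_jy^j$ with $y^j\in A_0$, $\lambda_j\ge0$ and $\sum_j\lambda_j\le1$. Put
$$w_i=\sum_j\lambda_j(|y_i^j|-t)_+,\qquad z_i=(\tau-t)|s_i|.$$
Convexity gives $w_i\ge(|x_i|-t)_+\ge z_i-|x_i-\tau s_i|$. Also
$$\sum_iz_i\ge\Psi-n^{0.7},\qquad\sum_iw_i\le\Big(\sum_j\lambda_j\Big)(\Psi+n^{0.7}).$$

These inequalities force $\sum_j\lambda_j\ge1/2$, so some $\lambda_j$ is at least $1/(2m)$. For this $j$ there are at least $n^{0.8}$ indices $i$ with $|y_i^j|\ge2t$. At each of them, $w_i\ge t/(2m)\ge2/t$ and $z_i\le1/t$. Therefore
$$2n^{0.7}\ge\sum_i(w_i-z_i)\ge\frac{n^{0.8}}t-n^{0.7}.$$
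This is false for large $n$.

**(b)** Let $\mu$ be the law of $(E_1-1,\dots,E_n-1)$, where the $E_i$ are independent standard exponential variables. It is centered and log-concave, with covariance $I$.

Let $A$ be the set of $y\in[-1,\infty)^n$ for which at least $n^{0.6}$ coordinates are at least $\frac13\log n-1$. The expected number of such coordinates is $n^{2/3}$, so $\mu(A)=1-o(1)$.

If $m\le\frac14\log n$, every point of $A^{(m)}$ has at least $n^{0.6}$ coordinates that are at least $\frac13\log n-m\ge1$. So every point of $\Lambda A^{(m)}$ has norm at least $n^{0.3}$. A convex set $K$ of positive measure contains $b(\mu^K)$, and Cauchy–Schwarz gives $|b(\mu^K)|\le\mu(K)^{-1/2}$. Hence $K\subset\Lambda A^{(m)}$ implies $\mu(K)\le n^{-0.6}$. ∎

## 8. Remarks

**Dependence on $\delta$.** Polynomial dependence on $1/\delta$ is necessary in Theorem 1. Take Lebesgue measure on $[0,1]$ and $A=[0,2\delta]\cup[1-2\delta,1]$. If $m<1/(2\delta)-1$, then $A(m)$ is a disjoint union of closed intervals of length $2\delta$. Each of them misses a part of $A$ of measure at least $2\delta$. Taking products with a cube gives the same example in every dimension. I have not optimized the exponent $C$.

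**What is not settled here.** The measure in Theorem 4(b) is not symmetric. For symmetric log-concave measures, I do not know whether a bounded number of summands suffices in Corollary 3. Song's Problem 0.8 asks for a bounded number of points but only a convex set of measure $q^{-n}$. Theorem 1 does not decide that question.
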